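\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}

\title{Fat tilings of space by convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

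\begin{document}
\maketitle

\begin{abstract}
The fatness of a three-dimensional cell complex is the ratio $(f_1+f_2)/(f_0+f_3)$. It is known to be unbounded on topological $3$-spheres, while the best constructions with convex cells approach~$9$. We prove that it is unbounded on $3$-diagrams, on complete fans in~$\R^4$, and on periodic face-to-face tilings of~$\R^3$ by convex polytopes. This answers Ziegler's fatness question for tilings. In our examples, almost every cell has many vertices and almost every vertex lies in many cells. The main step is a construction of polyhedral surfaces in~$\R^3$ which combine large convex faces with vertices of large degree. The question for convex $4$-polytopes remains open.
\end{abstract}

\section{Introduction}

\subsection{On subdivisions into convex pieces}

Cut a convex polygon into convex pieces which meet face to face. By Euler's formula, there are fewer edges than vertices and pieces together. Thus the average degree of a vertex and the average number of sides of a piece cannot both reach~$4$. In dimension~$3$, Euler's formula only controls the difference between the numbers of edges and of $2$-faces, and this argument is lost. This paper asks whether the convexity of the pieces can replace it.

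A \defn{polytopal complex} is a finite set of polytopes, closed under taking faces, any two of which intersect in a common (possibly empty) face. We call \defn{cells} its $3$-dimensional members and we denote by~$|\cC|$ the union of a complex~$\cC$.

\begin{definition}
A \defn{$3$-diagram} based on a $3$-polytope~$\Delta$ is a polytopal complex with union~$\Delta$, which contains the proper faces of~$\Delta$, and whose cells meet the boundary of~$\Delta$ in (possibly empty) faces of~$\Delta$. Let~$f_i$ be its number of $i$-faces, where~$\Delta$ counts as one more $3$-face. Its \defn{fatness} is
\[
\frac{f_1+f_2}{f_0+f_3}.
\]
\end{definition}

The standard examples are the Schlegel diagrams of $4$-polytopes~\cite[Lecture~5]{Zie95}. We use the same ratio for two related families. For a \defn{complete fan} in~$\R^4$, the number~$f_i$ counts the cones of dimension~$i+1$, and the rays play the role of vertices. For a \defn{periodic tiling}, that is, a locally finite face-to-face tiling of~$\R^3$ by convex polytopes which is invariant under~$\Z^3$, it counts the $i$-faces up to these translations.

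\subsection{Earlier work}

Fatness was introduced by David Eppstein, Greg Kuperberg and G\"unter Ziegler~\cite{EKZ03}. In~\cite{Zie02}, G\"unter Ziegler presented its boundedness as a key problem in the description of the $f$-vectors of $4$-polytopes, and raised the same question for face-to-face tilings of~$\R^3$. Two results frame the problem.

\begin{theorem}[\cite{EKZ03,Zie04}]\label{theo:known}
\begin{enumerate}[(i)]
\item Fatness is unbounded on strongly regular cell decompositions of the $3$-sphere.
\item For every~$\varepsilon>0$, there is a $4$-polytope of fatness at least~$9-\varepsilon$.
\end{enumerate}
\end{theorem}

The polytopes in~(ii) are projections of deformed products of polygons. This technique was analyzed by Raman Sanyal and G\"unter Ziegler~\cite{SZ10}, and extended to products of simple polytopes by Benjamin Matschke, Julian Pfeifle and Vincent Pilaud~\cite{MPP11}, \cite[Chapter~7]{Pil10}. To our knowledge, no diagram, fan or periodic tiling of fatness larger than~$9$ was known.

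The spheres in~(i) contain the product of a long path with a surface which has many more edges than vertices and faces. Such surfaces are plentiful as abstract objects. For example, multitriangulations provide \defn{equivelar} surfaces, whose faces are all $p$-gons and whose vertices all have degree~$q$, with~$p$ and~$q$ both large~\cite[Section~2.6]{Pil10}. The difficulty is to realize any of them with flat convex faces, since flatness imposes far more equations than there are coordinates. Peter McMullen, Christoph Schulz and J\"org Wills~\cite{MSW82,MSW83} realized equivelar surfaces in~$\R^3$ where one of~$p$ and~$q$ is arbitrarily large, but the other one is at most~$4$. Thilo R\"orig and G\"unter Ziegler~\cite{RZ11} found surfaces with both parameters large in high-dimensional wedge products. However, Thilo R\"orig and Raman Sanyal~\cite{RS12} obtained obstructions to preserving them when these polytopes are projected to dimension~$4$.

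\subsection{Our results}

We show that the convexity of the cells puts no bound on fatness.

\begin{theorem}\label{theo:main}
For every integer~$N$ and every~$\varepsilon>0$, there exist a $3$-diagram, a complete fan in~$\R^4$ and a periodic tiling of~$\R^3$ in each of which:
\begin{enumerate}[(i)]
\item the fatness is at least~$N$;
\item a proportion at least~$1-\varepsilon$ of the cells have at least~$N$ vertices; and
\item a proportion at least~$1-\varepsilon$ of the vertices lie in at least~$N$ cells.
\end{enumerate}
\end{theorem}

We do not claim that our diagrams are Schlegel diagrams, and we do not settle the problem for $4$-polytopes. The theorem does restrict the possible proofs of an upper bound. The known linear inequalities on the $f$-vectors of $4$-polytopes~\cite{Bay87,Zie02} are
\begin{equation}\label{eq:five}
f_0\ge5,\quad f_3\ge5,\quad f_1\ge2f_0,\quad f_2\ge2f_3,\quad 2f_1+2f_2\ge5f_0+5f_3-10.
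\end{equation}
Any further one would have to distinguish polytopes from diagrams:

\begin{corollary}\label{coro:cone}
Every affine inequality satisfied by the $f$-vectors of all $3$-diagrams is a consequence of Euler's relation and of the inequalities~\eqref{eq:five}.
\end{corollary}

Most of the work goes into the surfaces. Here, a \defn{polyhedral surface} is a $2$-dimensional polytopal complex whose union is a manifold. In particular, its faces are convex and it has no self-intersection.

\begin{theorem}\label{theo:surfaces}
Let~$k\ge2$ and~$r\ge1$.
\begin{enumerate}[(i)]
\item There is a polyhedral surface with boundary in~$\R^3$ in which every face is an $(r+3)$-gon with~$r$ interior vertices of degree~$2k$.
\item There is a closed polyhedral surface in~$\R^3$ whose vertices have average degree~$(2k+7)/3$ and whose faces have~$(2k+7)/2$ sides on average.
\end{enumerate}
\end{theorem}

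In Section~\ref{sec:framed}, we describe the data needed to thicken a surface into a complex of convex prisms. In Section~\ref{sec:brushes}, we construct our surfaces by induction on~$r$. At each step, all faces end in tips on a horizontal plane. We take affine copies of the surface, indexed by a grid with one direction for each tip, so that the~$k$ copies on a line of the grid meet at the corresponding tip and distinct copies meet nowhere else. Each meeting point becomes a vertex of degree~$2k$, beyond which all faces are extended. No new face is needed to connect the copies. In Section~\ref{sec:diagrams}, we complete the thickened surface to a diagram and cut it into many layers, so that the completion becomes negligible. This last idea is that of the proof of Theorem~\ref{theo:known}(i) in~\cite{EKZ03}.

\section{Framed complexes}\label{sec:framed}

\subsection{Definition and elementary properties}

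Let~$v$ be a vertex of a convex polygon~$A\subset\R^3$, and let~$\dot v$ be a vector not parallel to~$A$. The \defn{axis} at~$v$ is the line~$v+\R\dot v$, and the \defn{wedge} of~$A$ at~$v$ is
\[
W_v(A):=v+\R\dot v+\cone(A-v).
\]
It is bounded by two half-planes, one for each edge of~$A$ at~$v$. Projected along the axis, it becomes a sector of angle strictly between~$0$ and~$\pi$.

\begin{definition}
A \defn{framed complex} is a finite set~$\cA$ of convex polygons in~$\R^3$, with a vector~$\dot v$ attached to each of their vertices~$v$, such that:
\begin{enumerate}[(F1)]
\item for every edge~$[u,v]$ of a polygon~$A$, the vector~$\dot u-\dot v$ is a multiple of~$u-v$, and~$\dot v$ is not parallel to~$A$;
\item two polygons with no common vertex are disjoint;
\item if two distinct polygons have a common vertex~$v$, then the intersection of their wedges at~$v$ is either the axis, or the half-plane of a common edge.
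\end{enumerate}
\end{definition}

The first part of~(F1) says that the vectors~$\dot v$ form a parallel redrawing, in the sense of rigidity theory~\cite{Whi96}. The \defn{wall} of an edge~$[u,v]$ is the plane through this edge parallel to~$\dot v$, or equivalently to~$\dot u$. An invertible affine map sends framed complexes to framed complexes, its linear part acting on the vectors~$\dot v$.

\begin{observation}\label{obs:frames}
\begin{enumerate}[(i)]
\item For two polygons with a common edge~$[u,v]$, Condition~(F3) at~$v$ means that they lie on opposite sides of the wall. Indeed, two sectors of angle less than~$\pi$ with a common boundary ray meet only in this ray if and only if its line separates them.
\item Adding the same sufficiently small vector to all the~$\dot v$ preserves~(F1)--(F3). Indeed, the differences~$\dot u-\dot v$ do not change, while transversality, the condition in~(i), and the condition that two closed sectors meet only in their apex are open.
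\item Let~$b$ be a vertex of a polygon~$A$, and assume that~(F1) holds on the edges of~$A$ not containing~$b$. Then we can choose~$\dot b$ so that it holds on all edges of~$A$. Indeed, if~$u$ and~$w$ are the neighbors of~$b$, then~$\dot w-\dot u$ is parallel to~$A$. We write it as $\alpha(b-u)+\alpha'(w-b)$ and set~$\dot b:=\dot u+\alpha(b-u)$.
\end{enumerate}
\end{observation}

\subsection{Thickening}

For a face~$G$ of a polygon of a framed complex, define
\[
G_\tau:=\conv\{v+\tau\dot v\mid v\text{ vertex of }G\}
\qquad\text{and}\qquad
\widehat G:=\conv(G_0\cup G_\rho),
\]
where~$\rho>0$ is a fixed thickness.

\begin{lemma}\label{lem:thickening}
Let~$\cA$ be a framed complex. If~$\rho$ is small enough, then the polytopes~$\widehat A$, for~$A\in\cA$, are combinatorial prisms and are the cells of a polytopal complex~$\widehat\cA$. Two distinct ones are disjoint or meet in~$\widehat G$, for a common vertex or edge~$G$.
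\end{lemma}

\begin{proof}
By~(F1), for~$0\le\tau\le\rho$ the edge vectors of the closed polygon with vertices~$v+\tau\dot v$ are positive multiples of those of~$A$. Thus the~$A_\tau$ are convex polygons with the same edge directions, and they lie in distinct parallel planes. Since they have the same normal fan, we have~$(1-\lambda)A_0+\lambda A_\rho=A_{\lambda\rho}$ for~$0\le\lambda\le1$. Hence~$\widehat A$ is the union of the~$A_\tau$. Its facets are~$A_0$, $A_\rho$, and a trapezoid~$\widehat G$ for each edge~$G$ of~$A$.

If two polygons have no common vertex, their prisms are disjoint for small~$\rho$ by~(F2). Consider now a vertex~$v$ of~$A$. Since~$A_\tau\subset v+\tau\dot v+\cone(A-v)$, the prism~$\widehat A$ lies in~$W_v(A)$. It meets the axis in~$\widehat v$, and the half-plane of an edge~$G$ at~$v$ in~$\widehat G$. We conclude by~(F3).
\end{proof}

We regard~$\tau$ as an affine function on each prism. These functions agree on common faces.

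\section{Brushes}\label{sec:brushes}

We fix~$k\ge2$ and write~$[k]:=\{1,\dots,k\}$. A point of~$\R^3$ is denoted by~$(p,t)$, where~$p=(x,y)\in\R^2$ and~$t$ is the height. We identify~$\R^2$ with the plane~$t=0$.

\subsection{Definition and first example}

\begin{definition}
A \defn{brush} of length~$r\ge0$ is a non-empty framed complex in which each polygon has~$r+3$ vertices, labeled~$b,v_0,v_1,\dots,v_r,w$ in cyclic order, a vertex having the same label in all its polygons. We call~$b$ the \defn{heel}, $w$ the \defn{tip} and~$[v_r,w]$ the \defn{front edge}, and we require that:
\begin{enumerate}[(B1)]
\item the heel lies in one polygon, $v_0$ and~$w$ lie in two, and~$v_1,\dots,v_r$ lie in~$2k$; each edge of the path~$v_0,\dots,v_r,w$ is an edge of two polygons;
\item each polygon lies in the half-space~$t\ge0$ and meets the plane~$t=0$ exactly in its tip;
\item each polygon is parallel to a horizontal vector of the form~$(1,a)$, its \defn{trace}, which points from the line of the front edge to the side containing the polygon.
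\end{enumerate}
\end{definition}

\begin{example}\label{exm:start}
Consider the two triangles with vertices~$w=(0,0,0)$, $v_0=(0,0,1)$ and~$b=(1,\pm1,1)$, and attach the vector~$(1,0,0)$ to all four vertices. The wall~$y=0$ separates the triangles, and their traces are~$(1,\pm1)$. This is a brush of length~$0$.
\end{example}

The rest of this section proves the following statement, by induction from Example~\ref{exm:start}.

\begin{theorem}\label{theo:brush}
There exist brushes of every length~$r\ge0$.
\end{theorem}

Let~$\cB$ be a brush of length~$r$, and let~$w_e\in\R^2$, for~$e\in I$, be its tips. Denote by~$A_e^-$ and~$A_e^+$ the two polygons at~$w_e$, and by~$n_e^\pm=(1,a_e^\pm)$ their traces. By Observation~\ref{obs:frames}(i), these traces point to opposite sides of the wall of the common front edge. Therefore this wall is parallel to a horizontal vector~$m_e=(1,a_e)$, and we can choose the names so that
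\[
a_e^-<a_e<a_e^+ .
\]
Modulo the direction of the front edge, $\dot w_e$ equals a non-zero multiple~$\alpha_em_e$ of~$m_e$. If we add a small horizontal vector~$\xi$ to all the~$\dot v$, as allowed by Observation~\ref{obs:frames}(ii), the direction of~$m_e$ becomes that of~$\alpha_em_e+\xi$. Choosing~$\xi$ generic, we can thus assume that
\begin{equation}\label{eq:generic}
m_h\text{ is not parallel to }w_e-w_h,\quad\text{for all distinct }e,h\in I.
\end{equation}

\subsection{The local picture at a tip}

We first describe how~$k$ images of the pair~$A_e^\pm$ should be placed around a common axis. The vectors~$g_j$ below will give the directions of the new edges. The index~$j$ is taken modulo~$k$.

\begin{definition}\label{def:admissible}
A sequence~$L_1,\dots,L_k$ of linear maps of~$\R^2$ is \defn{admissible} for~$e\in I$ if there are vectors~$g_1,\dots,g_k\in\R^2$ such that:
\begin{enumerate}[(a)]
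\item $g_j+L_jm_e$ is a positive multiple of~$L_jn_e^+$, and~$g_j+L_{j+1}m_e$ is a positive multiple of~$L_{j+1}n_e^-$;
\item the vectors~$L_1m_e,g_1,L_2m_e,g_2,\dots,L_km_e,g_k$ are non-zero and turn once counterclockwise around the origin, all~$2k$ consecutive angles being strictly between~$0$ and~$\pi$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:local}
Let~$\theta>a_e^+-a_e^-$ and~$\theta_0\in\R$. The sequence of shears
\[
L_j(x,y):=\big(x,\;y+(\theta_0+j\theta)x\big),\qquad j=1,\dots,k,
\]
is admissible for~$e$, and so is every sufficiently close sequence.
\end{lemma}

\begin{proof}
Put~$\beta^+:=a_e^+-a_e$, $\beta^-:=a_e-a_e^-$ and~$\beta:=\beta^++\beta^-$. Write~$L_jm_e=(1,c_j)$, so that~$L_jn_e^\pm=(1,c_j\pm\beta^\pm)$. The difference~$D_j:=c_{j+1}-c_j$ equals~$\theta>\beta$ for~$j<k$, and~$-(k-1)\theta<0$ for~$j=k$. In both cases~$\nu_j:=D_j/(D_j-\beta)$ is positive. Define
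\[
g_j:=\frac{\beta}{D_j-\beta}\Big(1,\;c_j+\frac{\beta^+}{\beta}D_j\Big).
\]
A direct computation gives~$g_j+L_jm_e=\nu_jL_jn_e^+$ and~$g_j+L_{j+1}m_e=\nu_jL_{j+1}n_e^-$, which is~(a).

The slope of~$g_j$ is strictly between~$c_j$ and~$c_{j+1}$. For~$j<k$ its first coordinate is positive, so that~$L_1m_e,g_1,\dots,g_{k-1},L_km_e$ lie in the half-plane~$x>0$ with increasing slopes. The last vector~$g_k$ is a negative multiple of~$(1,c)$, with~$c_1<c<c_k$. Hence the counterclockwise angles from~$(1,c_k)$ to~$g_k$ and from~$g_k$ to~$(1,c_1)$ are strictly between~$0$ and~$\pi$. This is~(b).

Finally, $g_j$ is the intersection point of two lines with directions~$L_jn_e^+$ and~$L_{j+1}n_e^-$, which are not parallel since~$D_j\ne\beta$. This point depends continuously on the maps, and the inequalities in~(a) and~(b) are strict.
\end{proof}

\begin{example}
For~$k=2$, $\beta^\pm=1$ and~$(c_1,c_2)=(0,3)$, the four vectors of~(b) are~$(1,0)$, $(2,3)$, $(1,3)$ and~$-\frac15(2,3)$.
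\end{example}

\subsection{A grid of copies}

Our copies of~$\cB$ will be indexed by the grid~$[k]^I$. A \defn{line in direction~$e$} of this grid is a sequence~$s^1,\dots,s^k$ of points which agree outside the coordinate~$e$ and satisfy~$s^j_e=j$. Given $(2\times2)$-matrices~$M_{h,j}$, for~$h\in I$ and~$j\in[k]$, we define for~$s\in[k]^I$ and~$e\in I$
\[
L_s:=\mathrm{Id}+\sum_{h\in I}M_{h,s_h}
\qquad\text{and}\qquad
R_{s,e}(t):=w_e+\sum_{h\in I}M_{h,s_h}\,(w_e-w_h+t\,m_h).
\]
In the copy~$s$, the polygons~$A_e^\pm$ will stay close to the ray~$\{(R_{s,e}(t),t)\mid t\ge0\}$. The next lemma separates these rays.

\begin{lemma}\label{lem:grid}
The matrices~$M_{h,j}$ can be chosen so that:
\begin{enumerate}[(i)]
\item each~$L_s$ is invertible, each~$L_sn_e^\pm$ has a positive first coordinate, and~$L_{s^1},\dots,L_{s^k}$ is admissible for~$e$ along each line in direction~$e$;
\item $R_{s,e}(0)=R_{s',e'}(0)$ if and only if~$e=e'$ and~$s,s'$ agree outside the coordinate~$e$;
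\item there is~$\gamma>0$ such that~$\|R_{s,e}(t)-R_{s',e'}(t)\|\ge\gamma t$ for all~$t\ge0$, all~$e,e'\in I$ and all~$s\ne s'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take~$\theta>\max_e(a_e^+-a_e^-)$. For~$M_{h,j}(x,y)=(0,j\theta x)$, the map~$L_s$ is the shear of parameter~$\theta\sum_hs_h$. By Lemma~\ref{lem:local}, Property~(i) holds in a neighborhood of this choice. It suffices to show that~(ii) and~(iii) hold for almost all choices.

The ``if'' part of~(ii) always holds, since the term~$h=e$ vanishes in~$R_{s,e}(0)$. Conversely, $R_{s,e}(0)-R_{s',e'}(0)$ is an affine function of the matrices. If~$e\ne e'$, its constant term~$w_e-w_{e'}$ is non-zero. If~$e=e'$ and~$s_h\ne s'_h$ for some~$h\ne e$, the matrix~$M_{h,s_h}$ appears in it exactly once, applied to~$w_e-w_h\ne0$. In both cases it vanishes on a set of measure zero.

For~(iii), let~$s\ne s'$ and choose~$h$ with~$s_h\ne s'_h$. Write~$R_{s,e}(t)-R_{s',e'}(t)=q+tz$. For~$\lambda\ge0$, we have
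\[
z+\lambda q=M_{h,s_h}\big(m_h+\lambda(w_e-w_h)\big)+\text{terms not involving }M_{h,s_h}.
\]
By~\eqref{eq:generic}, the vector~$m_h+\lambda(w_e-w_h)$ never vanishes. Thus, for each~$\lambda$, the equation~$z+\lambda q=0$ defines an affine subspace of codimension~$2$ in the space of all choices. The union of these subspaces over~$\lambda\ge0$ is a semialgebraic set of codimension at least~$1$. Outside this set, the closed set~$\{z+\lambda q\mid\lambda\ge0\}$ is at positive distance from the origin. Let~$\gamma$ be the least of these finitely many distances. Taking~$\lambda=1/t$ gives~(iii).
\end{proof}

Note that these matrices and the constant~$\gamma$ depend only on the planar data~$w_e$, $n_e^\pm$ and~$m_e$.

\subsection{The inductive step}

\begin{proof}[Proof of Theorem~\ref{theo:brush}]
We fix matrices as in Lemma~\ref{lem:grid} and construct a brush of length~$r+1$.

\paragraph{First step: placing the copies.}
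A vertical stretching~$(p,t)\mapsto(p,Ct)$ with~$C>0$ sends~$\cB$ to a brush with the same~$w_e$, $n_e^\pm$ and~$m_e$. By~(B2), we can therefore assume that
\begin{equation}\label{eq:thin}
\|p-w_e\|\le\eta t\qquad\text{for all }(p,t)\in A_e^\pm,
\end{equation}
where~$\eta>0$ is as small as we wish. The front edge at~$w_e$ then has direction~$(d_e,1)$, with~$\|d_e\|\le\eta$. The direction of its wall is spanned by~$(d_e,1)$ and
\[
u_e:=(d_e-m_e,\,1).
\]
We add a multiple of~$(d_e,1)$ to~$\dot w_e$ so that it becomes a non-zero multiple of~$u_e$, and we correct the vectors at the heels by Observation~\ref{obs:frames}(iii). The walls of the common edges do not move, so~$\cB$ is still a brush.

For~$s\in[k]^I$, consider the invertible affine map
\[
T_s(p,t):=\Big(p+\sum_{h\in I}M_{h,s_h}\big(p-w_h-t(d_h-m_h)\big),\;t\Big).
\]
For every~$e\in I$, it can be rewritten as
\[
T_s(p,t)=\Big(R_{s,e}(t)+L_s(p-w_e)-t\sum_{h\in I}M_{h,s_h}d_h,\;t\Big).
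\]
By~\eqref{eq:thin}, if~$\eta$ is small enough, every point of~$T_s(A_e^\pm)$ at height~$t$ is within distance~$\gamma t/3$ of~$(R_{s,e}(t),t)$. By Lemma~\ref{lem:grid}(iii), the copies~$T_s(\cB)$ are thus pairwise disjoint in the open half-space~$t>0$.

By Lemma~\ref{lem:grid}(ii), their tips coincide in groups of~$k$. Namely, each line~$s^1,\dots,s^k$ in direction~$e$ gives one point
\[
v:=T_{s^1}(w_e)=\dots=T_{s^k}(w_e),
\]
which we call a \defn{junction}, and distinct lines give distinct junctions.

\paragraph{Second step: the copies around a junction.}
Fix a junction~$v$ as above, and write~$L_j:=L_{s^j}$ and~$P_j^\pm:=T_{s^j}(A_e^\pm)$. The term~$h=e$ in the definition of~$T_s$ vanishes on the whole axis~$w_e+\R u_e$. Hence the maps~$T_{s^1},\dots,T_{s^k}$ agree on this axis. Their linear parts send~$u_e$ to the same vector~$u$, of height~$1$, and~$\dot w_e$ to the same multiple~$\dot v$ of~$u$. So the~$k$ copies attach the same vector to~$v$.

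For~$p\in\R^2$ and~$t\in\R$, let~$\langle p,t\rangle$ denote the vector~$(p,0)+tu$. It has height~$t$, and its projection along the axis at~$v$ is~$p$. Since~$(d_e,1)=(m_e,0)+u_e$, the common edge of~$P_j^-$ and~$P_j^+$ leaves~$v$ in the direction
\[
\mu_j:=\langle L_jm_e,1\rangle,
\]
and~$P_j^\pm$ lies in the half-plane~$v+\R\mu_j+\R_{\ge0}\langle L_jn_e^\pm,0\rangle$.

Let~$g_1,\dots,g_k$ be given by the admissibility of~$L_1,\dots,L_k$, and put~$\omega_j:=\langle g_j,-1\rangle$. Condition~(a) of Definition~\ref{def:admissible} reads
\begin{equation}\label{eq:newedge}
\omega_j+\mu_j\in\R_{>0}\langle L_jn_e^+,0\rangle
\qquad\text{and}\qquad
\omega_j+\mu_{j+1}\in\R_{>0}\langle L_{j+1}n_e^-,0\rangle .
\end{equation}
Thus the ray~$v+\R_{>0}\,\omega_j$ points downwards and lies in the interior of the half-planes of both~$P_j^+$ and~$P_{j+1}^-$.

\paragraph{Third step: extending the polygons.}
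For a small~$\delta>0$, and at every junction, we define
\[
\tilde w_j:=v+\delta\omega_j,\qquad
\tilde P_j^+:=\conv(P_j^+\cup\{\tilde w_j\}),\qquad
\tilde P_{j+1}^-:=\conv(P_{j+1}^-\cup\{\tilde w_j\}).
\]
For small~$\delta$, all the points~$\tilde w_j$, over all junctions, are distinct.

We describe~$\tilde P_j^+$, the case of~$\tilde P_{j+1}^-$ being symmetric. The heel~$b$ of~$P_j^+$ has positive height and is not on the line of the front edge. So~$b-v$ is a combination of~$\mu_j$ and~$\langle L_jn_e^+,0\rangle$ with positive coefficients. By~\eqref{eq:newedge}, it is also such a combination of~$\mu_j$ and~$\omega_j$. Therefore~$\tilde w_j$ is strictly beyond the edge~$[v,b]$ of~$P_j^+$, and strictly beneath its front edge. For small~$\delta$ it is also strictly beneath the other edges, since~$v$ is. Hence~$\tilde P_j^+$ is a convex $(r+4)$-gon, obtained by replacing the edge~$[v,b]$ with~$[v,\tilde w_j]$ and~$[\tilde w_j,b]$. Its angle at~$v$ is spanned by~$\mu_j$ and~$\omega_j$.

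We give the label~$v_{r+1}$ to the junctions, and the points~$\tilde w_j$ are the new tips. We attach to~$\tilde w_j$ the vector~$\dot v$ of its junction, and we correct the vectors at the heels by Observation~\ref{obs:frames}(iii). Then~(F1) holds.

For~(F2), two polygons which were disjoint before the extension remain disjoint for small~$\delta$. By the first step, two polygons which were not disjoint had a common vertex, either in one copy of~$\cB$ or at a junction, and they keep it.

We check~(F3) according to the label of the common vertex.
\begin{itemize}
\item A vertex labeled~$v_0,\dots,v_r$ lies in a single copy of~$\cB$. Its wedges and the common edges at it are those of this copy.
\item At a junction, the wedge of~$\tilde P_j^+$ projects to the sector spanned by~$L_jm_e$ and~$g_j$, and that of~$\tilde P_{j+1}^-$ to the sector spanned by~$g_j$ and~$L_{j+1}m_e$. By Condition~(b), these~$2k\ge4$ sectors subdivide the plane. Two of them meet in the origin only, unless they are consecutive. In that case they meet in one ray, which is the projection of a common edge.
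\item The tip~$\tilde w_j$ lies only in~$\tilde P_j^+$ and~$\tilde P_{j+1}^-$. By the previous item they are on opposite sides of the wall of~$[v,\tilde w_j]$, and Observation~\ref{obs:frames}(i) applies.
\end{itemize}

We have obtained a framed complex. It satisfies~(B1) by construction, and~(B2) after a vertical translation by~$\delta$. Finally, by~\eqref{eq:newedge}, the horizontal vector~$L_jn_e^+$ points to the same side of the new front edge~$[v,\tilde w_j]$ as~$\mu_j$, that is, to the side of~$\tilde P_j^+$. Its first coordinate is positive by Lemma~\ref{lem:grid}(i), so a positive multiple of it is a trace. The same holds for~$L_{j+1}n_e^-$ and~$\tilde P_{j+1}^-$. This gives~(B3) and completes the induction.
\end{proof}

\subsection{Polyhedral surfaces}

By~(B1) and double counting, a brush of length~$r$ with~$F$ polygons has
\begin{equation}\label{eq:counts}
V=F\Big(2+\frac r{2k}\Big)\text{ vertices}
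\qquad\text{and}\qquad
E=F\,\frac{r+5}2\text{ edges}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theo:surfaces}]
Let~$\cB$ be a brush of length~$r$. By~(F2) and~(F3), its polygons and their faces form a polytopal complex. At a vertex labeled~$v_1,\dots,v_r$, the~$2k$ wedges have disjoint interiors and each has a neighbor on both sides, so they form a single cycle. At any other vertex, we see one polygon, or two polygons with a common edge. This proves~(i).

For~(ii), take~$r=2k$ and consider the boundary of~$\widehat\cB$. It consists of two copies of each polygon, and of one trapezoid for each of the~$2F$ boundary edges of~$\cB$. It is a closed surface, since~$\widehat\cB$ is combinatorially the product of~$\cB$ with a segment. It has~$2V=6F$ vertices, $2E+2F=(2k+7)F$ edges and~$4F$ faces.
\end{proof}

\section{From brushes to diagrams}\label{sec:diagrams}

\subsection{Completion}

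We use the following classical extension theorem. We need no bound on the size of the extension.

\begin{theorem}[{Bing~\cite[Section~I.2]{Bin83}}]\label{theo:bing}
Every finite geometric simplicial complex in~$\R^3$ is a subcomplex of a geometric triangulation of some tetrahedron.
\end{theorem}

Let~$\cC$ be a polytopal complex in~$\R^3$ whose maximal members are all $3$-dimensional. We say that a $2$-face of~$\cC$ is \defn{free} if it lies in only one cell. The topological boundary of~$|\cC|$ is the union of the free $2$-faces.

\begin{lemma}\label{lem:completion}
Such a complex~$\cC$ is a subcomplex of a $3$-diagram based on a tetrahedron, and is disjoint from the boundary of this tetrahedron.
\end{lemma}

\begin{proof}
We first attach a pyramid to each non-triangular free $2$-face~$\sigma$, one after the other. Let~$o$ be a point in the relative interior of~$\sigma$. A cell~$C$ not containing~$\sigma$ meets it in a common face. By the separation lemma~\cite[Section~1.2]{Ful93}, there is an affine function which is non-positive on~$C$, non-negative on~$\sigma$, and whose zero set in~$\sigma$ is~$\sigma\cap C$. It is positive near~$o$. Thus a pyramid over~$\sigma$ with apex close to~$o$ meets~$C$ exactly in~$\sigma\cap C$. Choosing the apex on the side opposite to the cell containing~$\sigma$, we obtain a larger polytopal complex. So we can assume that all free $2$-faces are triangles. Let~$\partial\cC$ be the simplicial complex they generate.

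Choose a tetrahedron~$\Delta$ containing~$|\cC|$ in its interior, and apply Theorem~\ref{theo:bing} to the union of~$\partial\cC$ and of the boundary complex of~$\Delta$. Add to~$\cC$ the resulting tetrahedra which lie in~$\Delta$ and whose interior misses~$|\cC|$. Such a tetrahedron can meet a cell of~$\cC$ only within~$|\partial\cC|$. Their intersection is therefore a union of common faces, and being convex, it is a single common face. We obtain a subdivision of~$\Delta$ which contains the proper faces of~$\Delta$.

Finally, we dilate~$\Delta$ from an interior point and fill the shell with four truncated pyramids. This ensures the boundary condition in the definition of a diagram.
\end{proof}

\subsection{Slicing}

We now cut the thickened brush into many layers without subdividing its boundary.

\begin{proposition}\label{prop:slicing}
Let~$k\ge2$ and~$r\ge1$. There are an integer~$F>0$ and $3$-diagrams~$\cD_S$, for~$S\ge2$, based on a tetrahedron, such that as~$S\to\infty$:
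\begin{enumerate}[(i)]
\item $\displaystyle (f_0,f_1,f_2,f_3)=SF\Big(2+\frac r{2k},\;\frac{r+9}2+\frac r{2k},\;\frac{r+7}2,\;1\Big)+O(1)$;
\item at least~$SF$ cells are combinatorial prisms over an $(r+3)$-gon;
\item at least~$(S-1)Fr/(2k)$ vertices lie in~$4k$ cells.
\end{enumerate}
\end{proposition}

\begin{proof}
Let~$\cB$ be a brush of length~$r$ with~$F$ polygons. By Lemmas~\ref{lem:thickening} and~\ref{lem:completion}, the complex~$\widehat\cB$ is contained in a diagram~$\cD$, which we fix independently of~$S$.

For a polygon~$A$ of~$\cB$, let~$\ell_A$ be the affine function which vanishes on the wall of~$[b,v_0]$ and equals~$1$ at~$v_1$. Let~$\ell'_A$ be the one which vanishes on the wall of~$[w,b]$ and equals~$1$ at~$v_r$. Both are non-negative on~$\widehat A$. Choose a concave piecewise affine function~$\psi$ on~$[0,\rho]$, which vanishes at~$0$ and~$\rho$ and has exactly~$S$ intervals of linearity. Take its maximum so small that, for all~$A$ and~$\tau$, the polygon
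\[
A'_\tau:=\{X\in A_\tau\mid \ell_A(X)\ge\psi(\tau)\text{ and }\ell'_A(X)\ge\psi(\tau)\}
\]
is obtained from~$A_\tau$ by shifting two edges, with no change of combinatorial type. Define
\[
\Phi:=\min\big(\psi(\tau),\,\ell_A,\,\ell'_A\big)\text{ on }\widehat A,
\qquad\text{and}\qquad
\Phi:=0\text{ on the other cells of }\cD.
\]

We claim that these definitions agree on common faces. Over the vertices~$v_1,\dots,v_r$ and over the edges between them, $\Phi=\psi(\tau)$. Over the edge~$[v_0,v_1]$, we have~$\Phi=\min(\psi(\tau),\ell_A)$. The restriction of~$\ell_A$ to the wall of this edge vanishes on the axis at~$v_0$ and equals~$1$ at~$v_1$, so it is the same for both polygons at this edge. The edge~$[v_r,w]$ is similar. Finally, $\Phi$ vanishes on all free $2$-faces of~$\widehat\cB$, and hence on its intersection with the other cells of~$\cD$.

Since~$\Phi$ is concave and piecewise affine on each cell, its domains of linearity subdivide this cell. The subdivision induced on a face depends only on the restriction of~$\Phi$ to that face. Hence these subdivisions fit together into a diagram~$\cD_S$.

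Each prism~$\widehat A$ is divided into~$S+2$ cells. For each interval of linearity of~$\psi$, the union of the corresponding~$A'_\tau$ is a combinatorial prism over~$A$, which we call a \defn{slice}. The other two cells are those where~$\Phi=\ell_A$ and where~$\Phi=\ell'_A$. Each of them is bounded by a free trapezoid of~$\widehat\cB$, by~$S$ quadrilaterals shared with slices, and by two end faces. So the number of faces of~$\cD_S$ not contained in a slice is bounded independently of~$S$.

The slices form a complex isomorphic to the product of~$\cB$ with a path of~$S$ edges. This gives~(ii) and~(iii). It also shows that the $f$-vector is~$S\,(V,V+E,E+F,F)+O(1)$, which is~(i) by~\eqref{eq:counts}.
\end{proof}

\subsection{Diagrams, fans and tilings}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
As~$S\to\infty$, the proportion of prisms among the cells of~$\cD_S$ tends to~$1$. The fatness, and the proportion of vertices counted in Proposition~\ref{prop:slicing}(iii), tend respectively to
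\[
\frac{2k(r+8)+r}{6k+r}\qquad\text{and}\qquad\frac{r}{4k+r}.
\]
As~$r\to\infty$, these two numbers tend to~$2k+1$ and~$1$. We obtain the required diagram by choosing first~$k\ge\max(N,2)$, then~$r\ge N$ large enough, and then~$S$ large enough.

For the fan, regard the base of~$\cD_S$ as a facet of a $4$-simplex containing the origin in its interior. The cones over the cells of~$\cD_S$ and over the other four facets form a complete fan. For the tiling, take the standard $\Z^3$-invariant triangulation of~$\R^3$, with six tetrahedra per unit cube, and replace each tetrahedron by an affine image of~$\cD_S$, in a periodic way. Both complexes are face-to-face, because the boundary of the base is not subdivided. Their face numbers are~$f_i(\cD_S)+O(1)$ and~$6f_i(\cD_S)+O(1)$, so the same limits hold.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:cone}]
In the hyperplane~$f_0-f_1+f_2-f_3=0$, the inequalities~\eqref{eq:five} define a cone whose apex is the $f$-vector~$(5,10,10,5)$ of the simplex. Its extreme rays have directions
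\[
(0,1,2,1),\quad(1,2,1,0),\quad(1,4,6,3),\quad(3,6,4,1),\quad(0,1,1,0).
\]
Let~$K$ be the closed convex hull of the $f$-vectors of $3$-diagrams. It contains the apex, so it suffices to show that its recession cone contains these five vectors. The first four come from the Schlegel diagrams of cyclic polytopes, of stacked polytopes, and of their polars. By Proposition~\ref{prop:slicing}(i) with~$r=2k$, the recession cone also contains~$(6,\,2k+11,\,2k+7,\,2)$ for all~$k\ge2$. Since it is closed, it contains~$(0,1,1,0)$.
\end{proof}

\section{Three open problems}

The first problem is the original one. Our construction controls the intersections of the cells, but it does not provide a convex lifting function.

\begin{question}
Is fatness bounded on convex $4$-polytopes? In particular, can the thickening of a framed complex with arbitrarily large ratio~$E/(V+F)$ be a subcomplex of a Schlegel diagram?
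\end{question}

The second problem concerns the exceptional faces. Every polygon of a brush has three vertices of small degree, and the completion of Lemma~\ref{lem:completion} uses tetrahedra.

\begin{question}
Does Theorem~\ref{theo:main} hold with~$\varepsilon=0$? Are there closed equivelar polyhedral surfaces in~$\R^3$ with both parameters arbitrarily large?
\end{question}

Finally, each step of the induction replaces~$F$ polygons by~$Fk^{F/2}$ polygons, so that our examples have tower size.

\begin{question}
How fast does the maximal fatness of a $3$-diagram grow with its number of vertices?
\end{question}

\end{document}
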